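\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\Ent}{{\mathrm H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\bh}{{\mathbf h}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Curvature and the distance problem]{Curvature and the distance problem on Riemannian manifolds of high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that curvature lowers Falconer's exponent $\frac d2$. If $d$ is large and the curvature tensor of a Riemannian $d$-manifold avoids a set of exponentially small measure, then every compact set of Hausdorff dimension greater than $(\frac14+\epsilon)d$ has a pinned distance set containing an interval. On every closed manifold this holds for a nonempty open set of metrics. In high dimensions, this disproves the prediction of Iosevich--Liu--Xi that $\frac d2$ is sharp on a generic manifold. The main new ingredient is a quadrilinear sum-product estimate whose gain is unbounded as $d\to\infty$.
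\end{abstract}
\maketitle

\section{Introduction}

In 1985 Falconer \cite{Fal} asked how large the Hausdorff dimension of a compact set $E\subset\R^d$ must be for its distance set to have positive Lebesgue measure. He showed that any dimension above $\frac{d+1}2$ is enough, and he built sets from the integer lattice which show that the threshold cannot be below $\frac d2$. After a long series of partial results, among them the exponent $\frac54$ of Guth, Iosevich, Ou and Wang \cite{GIOW} in the plane, a recent preprint of OpenAI \cite{OAI} shows that $\frac d2$ is the answer. See \cite{ILLLR} and \cite{BIY} for other accounts of the proof.

The same question makes sense on a $d$-dimensional Riemannian manifold $(M,g)$ with distance function $d_g$. For $E\subset M$ and $x\in M$, write
$$\Delta_g(E)=\{d_g(x,y):x,y\in E\},\qquad \Delta_{g,x}(E)=\{d_g(x,y):y\in E\}.$$
The work of Peres and Schlag \cite{PS} gives the exponent $\frac{d+1}2$. Iosevich, Liu and Xi \cite{ILX} obtained $\frac54$ on surfaces, and Jian, Liu and Xi \cite{JLX} obtained $\frac d2+\frac14+O(\frac1d)$ in general.

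The lower bound is a different matter, since a curved manifold has no lattices. When $d=2$ it can be recovered from subsets of a geodesic. For $d\ge3$, Iosevich, Liu and Xi \cite[Section 1]{ILX} predicted that a generic manifold should still contain sets of dimension just below $\frac d2$ with null distance set. We show that in high dimensions this is wrong by a factor of nearly two, or more.

\begin{theorem}\label{main}
For every $\sigma>\frac14$ there is $d_0$ with the following property. Every compact manifold $M$ without boundary of dimension $d\ge d_0$ carries a set $\mathcal G$ of smooth metrics, open in the $C^2$ topology and dense in the $C^0$ topology, such that if $g\in\mathcal G$ and $E\subset M$ is compact with $\dim_{\mathcal H}E>\sigma d$, then $\Delta_{g,x}(E)$ contains an interval for some $x\in E$.

If $M$ is the torus, then $\mathcal G$ contains real-analytic metrics arbitrarily close in $C^\infty$ to the standard flat metric.
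\end{theorem}

So the metrics for which $\frac d2$ is sharp are not even dense, and the exponent of the flat torus drops under arbitrarily small perturbations. The set $\mathcal G$ is defined by a pointwise condition which almost all curvature tensors satisfy.

\begin{theorem}\label{pointwise}
Let $\sigma>\frac14$ and $d\ge d_0(\sigma)$. There is an open, $O(d)$-invariant cone $\mathcal R$ of algebraic curvature tensors on $\R^d$, omitting a proportion at most $e^{-d^2}$ of the unit sphere, such that the following holds. Let $E$ be a compact subset of a smooth Riemannian $d$-manifold whose curvature lies in $\mathcal R$ at every point of $E$. Then $\Delta_{g,x}(E)$ contains an interval for all $x\in E$ outside a set of Hausdorff dimension at most $\sigma d$.
\end{theorem}

The number $\frac14$ appears because curvature enters $d_g^2$ as a quartic polynomial. It is sharp for the oscillatory integral estimate behind both theorems (Remark \ref{sharp}). We do not know the true threshold for metrics in $\mathcal G$, nor whether the conclusion holds for a $C^2$-dense set of metrics. Our $d_0$ is very large, and the question of \cite{ILX} stays open in low dimensions.

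The proof uses neither decoupling nor the method of \cite{OAI}. After localization the phase becomes a quadrilinear form, and we need a sum-product estimate for it. On the real line, Bourgain \cite{Bou} proved Fourier decay for products of fractal measures, and Orponen, de Saxc\'e and Shmerkin \cite{OdSS} showed that it holds once the dimensions add up to more than $1$. The numerology of our result is theirs. However, the decay exponent is small there, whereas we need it to exceed $1$. We achieve this with an argument in which every loss is a small multiple of $d$, so that the gain grows with the dimension.

The passage to approximate groups follows the flattening method of Bourgain and Gamburd \cite{BG}. Next, one would like to use the principle, due in its entropy form to Hochman \cite{Hoc}, that long sums fill up the scales at which a set branches. Its proof rests on the central limit theorem, which needs more summands than the dimension, and we cannot afford that many. We use convex hulls instead (compare \cite{FW}), together with two dimension-free tools: Maurey's empirical method \cite{Pis} and Milman's ellipsoid \cite{Mil}. Mann's theorem \cite{Mann} on sums of integers then shows that too many scales are filled.

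Section \ref{secosc} states the oscillatory integral estimate. Section \ref{secproof} proves it, up to three lemmas which occupy Sections \ref{secscales} and \ref{secconvex}. We apply it to distance sets in Section \ref{secdist} and construct the metrics in Section \ref{secrandom}.

{\bf Notation.} We put $e(t)=e^{2\pi it}$. The Euclidean norm is $|\cdot|$, the Hilbert--Schmidt norm of a tensor or linear map is $\|\cdot\|$, and $P_U$ is the orthogonal projection onto $U$. We also write $|A|$ for the cardinality of a finite set. In Sections \ref{secproof} and \ref{secconvex}, $C$ denotes constants which depend only on the parameters $\sigma,\kappa$ of Theorem \ref{osc}, and in particular \emph{not on $d$}. The constants in $\lesssim$ and $O(\cdot)$ may depend on $d$ and on all other fixed data, but not on $\lambda$ or $f$.

\section{An oscillatory integral estimate for fractal measures}\label{secosc}

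Let $T$ be a quadrilinear form on $\R^d$. Define linear maps $T_{h,\zeta}$ on $\R^d$ by
$$\xi\cdot T_{h,\zeta}\eta=T(\xi,h,\eta,\zeta).$$
For $\bh=(h_1,\dots,h_m)$, let $T_{\bh,\zeta}:\R^d\to(\R^d)^m$ have components $T_{h_i,\zeta}$. A sequence of vectors is \emph{$m$-independent} if each has length at most $1$ and distance at least $1/m$ from the span of its predecessors. Throughout, $l=m^3$.

\begin{definition}\label{nondeg}
Let $T\ne0$, rescaled so that $\|T\|=d^{3/2}$. We call $T$ \emph{$(m,\kappa)$-nondegenerate} if the following holds. Suppose that $h_1,\dots,h_m,\zeta_1,\dots,\zeta_l$ is $m$-independent, that $\|T_{\bh,\zeta_j}\|\le m\sqrt d$ for all $j$, and that $U_1,\dots,U_l\subset\R^d$ are subspaces of dimension at least $d/m$. Then the operator
$$\sum_{j=1}^lT_{\bh,\zeta_j}P_{U_j}T_{\bh,\zeta_j}^*\quad\text{on }(\R^d)^m$$
has fewer than $4d$ eigenvalues $\le\kappa$.
\end{definition}

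In words, the spaces $T_{\bh,\zeta_j}U_j$ robustly span all but $4d$ of the $md$ dimensions. The condition is invariant under $O(d)$ and under nonzero scalars. It is open, because the configurations violating it are described by closed conditions in a compact space.

\begin{theorem}\label{osc}
For every $\sigma>\frac14$ there is $m\ge16$ such that for all $0<\kappa\le1\le\gamma$ and all $d\ge d_0(\sigma,\kappa,\gamma)$ the following holds. Let $\phi$ be real and smooth near $[0,1]^d\times[0,1]^d$, with $\partial_x^2\partial_y^2\phi$ everywhere $(m,\kappa)$-nondegenerate. Let $\mu$ be a probability measure on $[0,1)^d$ with $\mu(B(x,r))\lesssim r^{\sigma d}$. Then
\begin{equation}\label{decay}
\int\Big|\int e(\lambda\phi(x,y))f(y)\,d\mu(y)\Big|\,d\mu(x)\lesssim(1+|\lambda|)^{-\gamma}\sup|f|.
\end{equation}
\end{theorem}

\begin{remark}\label{sharp}
The constant $\frac14$ cannot be lowered. By Proposition \ref{random} and openness, there is a curvature tensor $R$ with integer entries for which $\phi(x,y)=R(x,y,y,x)$ satisfies the hypothesis. Falconer's set $E$ of dimension $s$ lies in the $q^{-d/s}$-neighborhood of $q^{-1}\Z^d$ for infinitely many $q$. So $\phi(E\times E)$ is covered by $O(q^4)$ intervals of length $O(q^{-d/s})$, and it is null if $s<\frac d4$. This is incompatible with \eqref{decay} for $\gamma>1$.
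\end{remark}

\section{Proof of Theorem \ref{osc}}\label{secproof}

\subsection{Scales and constants}
We need two lemmas on sets of integers. They are proved in Section \ref{secscales}.

\begin{lemma}\label{mann}
For every $\alpha>0$ there is $\theta>0$ such that the following holds for large $n$. Let $\sigma_1,\dots,\sigma_4\in[\alpha,1]$ have sum at least $1+\alpha$. Let $A_1,\dots,A_4\subset[0,n)\cap\Z$ satisfy
$$|A_1|\ge\sigma_1n,\qquad|A_i\cap[0,t)|\ge\sigma_it-\theta n\quad(t\le n,\ i=2,3,4).$$
Then at least $\theta n^3$ quadruples in $A_1\times\dots\times A_4$ have sum in $[n-3,n]$.
\end{lemma}

\begin{lemma}\label{windows}
For every $\sigma>\frac14$ there is $\alpha>0$ such that for every $\theta>0$ there is $c>0$ for which the following holds when $N$ is large. Let $f_1=f_2$ and $f_3=f_4$ be functions $[0,N)\cap\Z\to[0,1]$ with $\sum_{j<t}f_i(j)\ge\sigma t-cN$ for $t\le N$. Then there are integers $w\ge cN$ and $a_1,\dots,a_4$, and numbers $\sigma_i\in[\alpha,1]$ with sum at least $1+\alpha$, such that
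\begin{equation}\label{align}
a_1+a_2+a_3+a_4+w=N,\qquad a_2,\ a_4,\ a_1-a_2,\ a_3-a_4\ge w,
\end{equation}
\begin{equation}\label{local}
\sum_{0\le j<t}f_i(a_i+j)\ge\sigma_it-\theta w\qquad(t\le w).
\end{equation}
\end{lemma}

Take $\alpha$ from Lemma \ref{windows} and put $\delta=\alpha/22$. Take $\theta\le\delta$ from Lemma \ref{mann}, applied with $\alpha/2$, and then $c$ from Lemma \ref{windows}. Let $b$ be a power of $2$ such that $b^\delta$ exceeds a large absolute constant, and fix
$$m\ge\max\{b,\,10^3/(\theta c\delta)\}.$$
All of these depend only on $\sigma$. Given $\kappa$ and $\gamma$, we choose, in this order, a large integer $P$, a small $\epsilon>0$, a large integer $I$, and a large $d_0$. We put
$$k=b^{2P},\qquad q=kl,\qquad J=2^I,$$
and we require $5q\epsilon\le\delta\theta/20$.

A \emph{cube of depth $n$} is a half-open $b$-adic cube of side $b^{-n}$, and its \emph{children} are its subcubes of depth $n+1$. Logarithms and entropies are to base $b$. For a random vector $X\in\R^n$ with finitely many values, let
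$$\Ent_{t,t'}(X)=\Ent\big(\lfloor b^{t'}X\rfloor\,\big|\,\lfloor b^tX\rfloor\big),\qquad t<t',$$
and define $\Ent_{t,t'}(X|\Xi)$ by conditioning also on $\Xi$. We use three standard facts.
\begin{enumerate}
\item[(E1)] $\Ent_{t,t'}(X)-\Ent_{t,t'}(X|\Xi)$ is nonnegative, and its sum over disjoint intervals $[t,t')$ is at most $\Ent(\Xi)$.
\item[(E2)] $\Ent_{t,t'}((X_1,\dots,X_m)|\Xi)\le\sum_i\Ent_{t,t'}(X_i|\Xi)$.
\item[(E3)] If $X-X'$ is within $K\sqrt n\,b^{-t}$ of a function of $\Xi$, then $\Ent(\lfloor b^tX\rfloor|\Xi)$ and $\Ent(\lfloor b^tX'\rfloor|\Xi)$ differ by at most $C_Kn$.
\end{enumerate}
The last holds because a ball of radius $K\sqrt n$ meets at most $(5K+5)^n$ unit cubes of the grid, by comparing volumes.

\subsection{Reduction to a quadrilinear phase}
By conjugation we may take $\lambda>0$. Suppose that $|f|\le1$, that $\lambda$ is large, and that the left side of \eqref{decay} exceeds $\lambda^{-\gamma}$. We shall reach a contradiction. Define $N$ by $b^N\le\lambda<b^{N+1}$.

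By Keleti and Shmerkin \cite[Corollary 3.5]{KS}, all but $b^{-(\gamma+1)N}$ of the mass of $\mu$ splits into disjoint pieces, each of mass at least $b^{-(\gamma+1)N}(2d\log_2b+2)^{-N}$, whose normalizations $\mu'$ are \emph{regular}. This means that there are $\beta_0,\dots,\beta_{N-1}\in[0,d]$ with
\begin{equation}\label{regular}
\tfrac12b^{-\beta_j}\le\mu'(Q')/\mu'(Q)\le b^{-\beta_j}
\end{equation}
whenever $Q$ has depth $j$ and $Q'$ is a child of positive mass. The ball condition on $\mu$ gives $\sum_{j<t}\beta_j/d\ge\sigma t-cN$, since $d$ is large.

By averaging, the left side of \eqref{decay} is still at least $\lambda^{-\gamma}/2$ when $x$ and $y$ are distributed according to two regular pieces. Apply Lemma \ref{windows}, with $f_1=f_2$ the sequence $\beta_j/d$ for $x$ and $f_3=f_4$ that for $y$. By averaging again, we may condition $x$ on a cube of depth $a_2$ with lower corner $x_0$, and $y$ on a cube of depth $a_4$ with lower corner $y_0$. Write
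$$x=x_0+b^{-a_2}h+b^{-a_1}\xi,\qquad y=y_0+b^{-a_4}\zeta+b^{-a_3}\eta,$$
where the first two terms give the lower corner of the cube of depth $a_1$, respectively $a_3$, containing the point. Thus $\xi,h,\eta,\zeta\in[0,1)^d$. The laws of $\xi$ given $h$, of $h$, of $\eta$ given $\zeta$, and of $\zeta$ are regular down to depth $w$, with exponents $df_i(a_i+n)$ for $i=1,2,3,4$ respectively.

Let $\eta'$ be a conditionally independent copy of $\eta$ given $\zeta$, and let $y'$ be the corresponding point. Put $\omega=(\zeta,\eta,\eta')$ and $v=\eta-\eta'$. By Cauchy--Schwarz, the function
$$F(x)=\E_\omega\,f(y)\overline{f(y')}\,e\big(\lambda\phi(x,y)-\lambda\phi(x,y')\big)\in[0,1]$$
has mean at least $\lambda^{-2\gamma}/4$. Call $h$ \emph{popular} if $\E[F|h]\ge\lambda^{-2\gamma}/8$. The popular $h$ have probability at least $\lambda^{-2\gamma}/8$.

Write $\partial_x^2\partial_y^2\phi(x_0,y_0)=\tau T$ with $\tau>0$ and $\|T\|=d^{3/2}$. Put $D=b^w$ and $\lambda'=\tau\lambda b^{-N}$, so that $1\lesssim\lambda'\lesssim1$. Subtracting first-order Taylor polynomials, in $y$ and then in $x$, we get
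$$\phi(x,y)=\phi_0(x)+\phi_1(x)\cdot(y-y_0)+\psi_0(y)+\psi_1(y)\cdot(x-x_0)+\chi(x,y).$$
Here $\psi_1$ vanishes to second order at $y_0$. With $\dot x=x-x_0$ and $\dot y=y-y_0$,
$$\partial_x\partial_y\chi(x,y)[\,\cdot\,,v]=\int_0^1\!\!\int_0^1\partial_x^2\partial_y^2\phi(x_0+s\dot x,y_0+t\dot y)[\,\cdot\,,\dot x,v,\dot y]\,ds\,dt.$$
By \eqref{align}, the $\xi$-gradient of $\lambda\chi(x,y)-\lambda\chi(x,y')$ is therefore $\lambda'D\,T_{h,\zeta}v+O(1)$. Its higher $\xi$-derivatives are $O(\lambda b^{-2a_1-a_3-a_4})=O(1)$. Let
$$\Psi=\tau^{-1}b^{a_2+a_3+a_4}(\psi_1(y)-\psi_1(y'))=O(b^{a_2}),$$
and define
\begin{equation}\label{uz}
\begin{aligned}
u(\omega)&=(\lfloor b^Nv\rfloor,\lfloor\Psi\rfloor)\in\Z^{2d},\\
z_h(\omega)&=\big\lfloor D(\Psi-\lfloor\Psi\rfloor+T_{h,\zeta}v)\big\rfloor\in\Z^d.
\end{aligned}
\end{equation}
Then $u=O(b^N)$ does not depend on $h$, we have $z_h=O(D)$, and
\begin{equation}\label{phase}
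\lambda\phi(x,y)-\lambda\phi(x,y')=\Lambda_h(\xi)\cdot u(\omega)+\lambda'\xi\cdot z_h(\omega)+c_h(\omega)+\mathcal E_h(\xi,\omega)
\end{equation}
for some real functions $\Lambda_h$, $c_h$. The error $\mathcal E_h$ and all its $\xi$-derivatives are $O(1)$ on $[-1,2]^d$.

\subsection{Approximate groups}
Fix a popular $h$. Let $\nu$ be the law of $(u,z_h)$, and let $p(z|u)$ be the conditional probabilities of $\nu^{*J}$. Put
$$L=D^{(1-\sigma_1+2\delta)d},\qquad\Gamma=\{(u,z)\in\operatorname{supp}\nu^{*J}:p(z|u)\ge1/L\}.$$
Each fiber of $\Gamma$ over $\Z^{2d}$ has at most $L$ points, and $|\Gamma|\le b^{4dN}$.

By \eqref{local}, given $h$, the variable $\xi$ lies in any one cube of depth $w$ with probability at most $D^{-(\sigma_1-\delta)d}$. Hence
$$\E_\xi\Big|\sum_{z\in\Z^d,\ z=O(D)}a_z(\xi)e(\lambda'\xi\cdot z)\Big|^2\lesssim D^{(1-\sigma_1+\delta)d}\sum_z\|a_z\|_{C^{d+1}([-1,2]^d)}^2.$$
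For constant $a_z$ this follows from orthogonality, as the sum is locally constant at scale $1/D$. In general, cut off the $a_z$ and expand them in Fourier series.

Now expand $F^J$ using \eqref{phase}. The terms with $(u,z)\in\Gamma$ contribute at most $\nu^{*J}(\Gamma)$. For the others, condition on $u$, which makes $\Lambda_h$ irrelevant, and apply the last inequality. They contribute $O(D^{-\delta d/2})$ in $L^2$. Since $\E[F^J|h]\ge(\lambda^{-2\gamma}/8)^J$, $w\ge cN$ and $d$ is large,
\begin{equation}\label{Gamma}
\nu^{*J}(\Gamma)\ge\lambda^{-3\gamma J}.
\end{equation}

\begin{lemma}\label{bsg}
Let $\nu$ be a finitely supported probability measure on an abelian group, and $\Gamma$ a finite set with $\nu^{*2^I}(\Gamma)\ge p$, where $0<p\le\frac12$. Put $K=|\Gamma|^{1/I}p^{-8^I}$. Then some translate of $\Gamma$ has a subset $B$ with $\nu(B)\ge K^{-C_0}$ and $|B+B|\le K^{C_0}|B|$, where $C_0$ is absolute.
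\end{lemma}

\begin{proof}
Let $\nu_i=\nu^{*2^i}$ and $p_i=p^{8^{I-i}}$. Let $n_i$ be the least size of a subset of a translate of $\Gamma$ with $\nu_i$-mass at least $p_i$. Since $\nu_{i+1}$ is an average of translates of $\nu_i$, we have $1\le n_0\le\dots\le n_I\le|\Gamma|$. Choose $i$ with $n_{i+1}\le|\Gamma|^{1/I}n_i$, let $S$ attain $n_{i+1}$, and put $\rho=p_{i+1}^4$.

By Cauchy--Schwarz, four independent samples of $\nu_i$ satisfy $\{x,x'\}+\{y,y'\}\subset S$ with probability at least $\rho$. So there are translates $A,A'$ of $S$ such that $\{(x,y)\in A\times A':x+y\in S\}$ has mass at least $\rho$. In each of $A,A'$, the atoms heavier than $1/n_i$ have total mass less than $p_i\le\rho/16$, by minimality of $n_i$. The atoms lighter than $\rho/(16n_{i+1})$ have total mass at most $\rho/16$. After both kinds are deleted, at least $\rho n_i^2/2$ pairs still have sum in $S$.

The Balog--Szemer\'edi--Gowers theorem \cite[Theorem 2.29]{TV} and Ruzsa's inequalities give a set $A''$ of at least $K^{-O(1)}n_i$ remaining atoms with $|A''+A''|\le K^{O(1)}|A''|$, the constants being absolute. Then $\nu_i(A'')\ge K^{-O(1)}$, and some translate of $A''$ has at least this $\nu$-mass.
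\end{proof}

By \eqref{Gamma} and the choice of $I$ and $d_0$, we obtain $B_h\subset\Z^{2d}\times\Z^d$ with fibers of size at most $L$, such that $|B_h+B_h|\le b^{\epsilon dw}|B_h|$ and the event
$$\Omega_h=\{\omega:(u(\omega),z_h(\omega))\in B_h\}$$
has probability at least $b^{-\epsilon dw}$. With $qB_h$ the $q$-fold sumset, let
$$G_h=\{z:(0,z)\in qB_h-qB_h\}.$$
If $B_h$ has $n$ nonempty fibers, then $n|G_h+G_h|\le|(2q+1)B_h-2qB_h|\le b^{5q\epsilon dw}|B_h|$ by the Pl\"unnecke--Ruzsa inequality. The largest fiber shows that $|B_h|/n\le\min\{L,|G_h|\}$. Therefore
\begin{equation}\label{group}
|G_h|\le D^{(1-\sigma_1+3\delta)d},\qquad|G_h+G_h|\le D^{\delta\theta d/20}|G_h|.
\end{equation}

Let $Z_h$ be uniformly distributed on the bounded set $(kdD)^{-1}G_h$, and consider the depths at which it is deficient,
$$\cD_h=\{n\in[0,w):\Ent_{n,n+P}(Z_h)\le(1-2\delta)dP\}.$$
Since $\sum_n\Ent_{n,n+P}(Z_h)\le P\log|G_h|$, the first bound in \eqref{group} gives $|\cD_h|\ge(\sigma_1-5\delta)w$.

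Call a probability or a proportion \emph{large} if it is at least $b^{-C\epsilon dw}$. Both $2^{-w}$ and $\lambda^{-3\gamma}$ are large. So there is a set $\mathcal H$ of popular values of $h$, lying in distinct cubes of depth $w$ whose total probability is large, for which $\cD_h=\cD$ is the same set.

\subsection{Choosing the points}
For $i=2,3,4$ let $A_i=\{n\in[0,w):f_i(a_i+n)\ge2\delta\}$. By \eqref{local}, $|A_i\cap[0,t)|\ge(\sigma_i-2\delta)t-\theta w$. Apply Lemma \ref{mann} with $A_1=w-1-\cD$. It gives at least $\theta w^3/4$ triples $(n_2,n_3,n_4)\in A_2\times A_3\times A_4$ whose sum $t$ is within $2$ of $\cD$. Discard those with $t>(1-\theta/100)w$. At least $0.23\,\theta w^3$ triples remain, and we call them \emph{useful}. They satisfy
\begin{equation}\label{deficient}
\Ent_{t,t+P}(Z_h)\le(1-\delta)dP\qquad(h\in\mathcal H).
\end{equation}

We shall use the following observation for $h$, for $\eta$ given $\zeta$, and for $\zeta$, that is, for $i=2,3,4$. Let $Y$ be a set of values in distinct cubes of depth $w$, whose total probability is large. By \eqref{regular}, a cube of depth $n$ has at most $\bar r_n=2b^{df_i(a_i+n)}$ children of positive mass, and $|Y|/\prod\bar r_n$ is large. Dyadic pigeonholing from depth $w$ upward costs a factor $(Cd)^{-w}$, which is large. It gives a \emph{uniform} subset of $Y$: every cube of depth $n$ which meets it has exactly $r_n$ children which meet it, and $\prod r_n/\bar r_n$ is large. Call $n$ \emph{rich} if $r_n\ge b^{\delta d}$. A depth in $A_i$ which is not rich has $r_n/\bar r_n\le b^{-\delta d}$. Hence
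\begin{equation}\label{rich}
\text{all but $C\epsilon w$ depths in $A_i$ are rich.}
\end{equation}

\begin{lemma}\label{select}
Let $Y\subset[0,1)^d$ be a finite set, evenly divided among at least $b^{\delta d}$ cubes of depth $1$. Let $\mathsf Q$ be a nonnegative quadratic form of trace at most $d$, let $V_0$ be a subspace of dimension at most $m$, and let $r\le l$. Then a proportion at least $10^{-d(r+1)}$ of the tuples $(y_0,\dots,y_r)\in Y^{r+1}$ have this property: each $v_i=(y_i-y_0)/\sqrt d$, $i\ge1$, satisfies $\mathsf Q(v_i)\le4$ and has distance at least $1/b$ from $V_0+\operatorname{span}(v_1,\dots,v_{i-1})$.
\end{lemma}

\begin{proof}
By the arithmetic-geometric mean inequality, the ellipsoid $\{|v|^2+\mathsf Q(v)\le1\}$ fills at least $2^{-d/2}$ of the unit ball. So $5^d$ of its translates cover the ball, and one of them contains $5^{-d}|Y|$ points of $Y/\sqrt d$. Choose the $y_i$ successively among these. The $\sqrt d/b$-neighborhood of an affine subspace of dimension at most $m+l$ meets at most $C\cdot15^d$ cubes of depth $1$ in $[0,1)^d$. As $b^\delta$ and $d$ are large, at most half of the candidates are excluded at each step.
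\end{proof}

\emph{Choice of $h_0,\dots,h_m$.} With large probability, $\mathcal H_\omega=\{h\in\mathcal H:\omega\in\Omega_h\}$ is a large proportion of $\mathcal H$. For each such $\omega$ take a uniform subset of $\mathcal H_\omega$. After discarding some $\omega$, we may assume that the set of rich depths does not depend on $\omega$. By \eqref{rich}, some rich $n_2$ occurs in at least $0.22\,\theta w^2$ useful triples.

Apply Lemma \ref{select} in each cube of depth $n_2$, rescaled, with $r=m$, $V_0=\{0\}$ and $\mathsf Q(h)=d^{-2}\|T(\cdot,h,\cdot,\cdot)\|^2$. Since $\prod r_n/\bar r_n$ is large, the resulting tuples in $\mathcal H_\omega$ form a large proportion of all $(m+1)$-tuples in $\mathcal H$ which lie in a common cube of depth $n_2$. By Fubini's theorem, one of them, $(h_0,\dots,h_m)$, is such that
$$\Omega=\Omega_{h_0}\cap\dots\cap\Omega_{h_m}$$
has large probability. Put $\tilde h_i=b^{n_2}(h_i-h_0)/\sqrt d$ and $\bh=(\tilde h_1,\dots,\tilde h_m)$.

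\emph{Choice of $\zeta_0,\dots,\zeta_l$.} With large probability, $\zeta$ is such that the conditional probability of $\Omega$ is large. Take a uniform set of such $\zeta$. Some rich $n_4$ occurs with $n_2$ in at least $0.21\,\theta w$ useful triples. Apply Lemma \ref{select} in one cube of depth $n_4$, with $r=l$, $V_0=\operatorname{span}\bh$ and $\mathsf Q(\zeta)=\|T_{\bh,\zeta}\|^2/(4md)$. We obtain $\zeta_0,\dots,\zeta_l$ such that, with
$$\tilde\zeta_j=b^{n_4}(\zeta_j-\zeta_0)/\sqrt d,\qquad T_j=T_{\bh,\tilde\zeta_j},$$
the sequence $\tilde h_1,\dots,\tilde h_m,\tilde\zeta_1,\dots,\tilde\zeta_l$ is $m$-independent and $\|T_j\|\le4\sqrt{md}\le m\sqrt d$. So Definition \ref{nondeg} applies to the $T_j$.

\emph{Choice of the $\eta$.} For $1\le j\le l$, fix $\eta_j'$ such that $(\zeta_j,\eta,\eta_j')\in\Omega$ with large conditional probability, and let $Y_j$ be a uniform set of such $\eta$. At least $\theta w/5$ depths $n$ are rich for all the $Y_j$ and make $(n_2,n,n_4)$ useful. Let $\cN$ be a $P$-separated set of them with
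\begin{equation}\label{many}
|\cN|P\ge\theta w/5.
\end{equation}

Finally, let $V\subset(\R^d)^m$ be spanned by the left singular vectors of the $T_j$ with singular value above $m^3$. Then $\dim V\le lm^2d/m^6\le d$. The maps $S_j=P_{V^\perp}T_j$ have operator norm at most $m^3$. By Definition \ref{nondeg} and the min-max principle, whenever all $\dim U_j\ge d/m$,
\begin{equation}\label{span}
\sum_jS_jP_{U_j}S_j^*\ \text{ has fewer than $5d$ eigenvalues}\le\kappa.
\end{equation}

\subsection{Growth of entropy}
The next lemma is the main step, and is proved in Section \ref{secconvex}. Its point is that the number $k$ of summands does not depend on $d$.

\begin{lemma}\label{convex}
There are random points $\eta_{j,r}\in Y_j$, for $j\le l$ and $r\le k$, not necessarily independent, such that $X=\frac1k\sum_{j,r}S_j\eta_{j,r}$ satisfies
$$\Ent_{n,n+P}(X)\ge(m-5)dP-Cd\qquad\text{for all }n\in\cN.$$
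\end{lemma}

Write $X=(X_1,\dots,X_m)$ and $\omega_{j,r}=(\zeta_j,\eta_{j,r},\eta_j')\in\Omega$. Put
$$\Sigma_i=\frac1{kdD}\sum_{j,r}z_{h_i}(\omega_{j,r}),\qquad
\Xi=\Big(\sum_{j,r}u(\omega_{j,r}),\ \Sigma_0,\ \Big\lfloor\frac Dk\sum_{j,r}P_VT_j\eta_{j,r}\Big\rfloor\Big).$$
Counting values gives $\Ent(\Xi)\le2dN+2dw+O(1)\le5dN$. By \eqref{uz},
$$\Sigma_i-\Sigma_0=\frac1{kd}\sum_{j,r}T_{h_i-h_0,\zeta_j}(\eta_{j,r}-\eta_j')+O(D^{-1}).$$
Split $\zeta_j=\zeta_0+\sqrt d\,b^{-n_4}\tilde\zeta_j$. The first component of $\Xi$ determines $\sum(\eta_{j,r}-\eta_j')$, and hence the contribution of $\zeta_0$, up to $O(b^{-N})$. The $\eta_j'$ are constants, and the last component of $\Xi$ accounts for $T_j-S_j$. It follows that
$$\Sigma_i=b^{-n_2-n_4}X_i+(\text{a function of }\Xi)+O(D^{-1}).$$

Let $\cN'=\cN+n_2+n_4$. Its elements are at most $(1-\theta/100)w$, so the error $O(D^{-1})$ is less than $b^{-t-P}$ for $t\in\cN'$. By (E3), (E2), (E1) and Lemma \ref{convex},
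$$\sum_{i=1}^m\sum_{t\in\cN'}\Ent_{t,t+P}(\Sigma_i|\Xi)\ge|\cN|\big((m-5)dP-Cd\big)-5dN.$$
The cost $5dN$ of conditioning is shared among $m$ values of $i$. By \eqref{many} and the choice of $m$ and $P$, there are an index $i$ and a value of $\Xi$ such that the conditioned variable $\Sigma=\Sigma_i$ satisfies
\begin{equation}\label{full}
\sum_{t\in\cN'}\Ent_{t,t+P}(\Sigma)\ge(1-\delta/4)|\cN|dP.
\end{equation}

Put $h=h_i$. The $q$ points $(u,z_h)(\omega_{j,r})$ lie in $B_h$, and the sum of their first components is now fixed. So $\Sigma$ takes values in a translate of $(kdD)^{-1}G_h$. Take $Z_h$ independent of $\Sigma$. Then $\Ent(Z_h+\Sigma)\le\log|G_h+G_h|$.

On the other hand, divide $[0,w)$ into the intervals $[t,t+P)$, $t\in\cN'$, and at most $|\cN|+1$ gaps. On each of these intervals, (E1) and (E3) show that the entropy of $Z_h+\Sigma$ is at least that of either summand, minus $Cd$. Use $Z_h$ on the gaps and $\Sigma$ elsewhere. Since $\Ent_{0,w}(Z_h)=\log|G_h|-O(1)$, we find from \eqref{deficient}, \eqref{full} and \eqref{many} that
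$$\log|G_h+G_h|-\log|G_h|\ge|\cN|d\big(\tfrac34\delta P-C\big)-O(1)\ge\tfrac1{10}\delta\theta dw-O(1).$$
For large $\lambda$ this contradicts \eqref{group}, and Theorem \ref{osc} follows.

\section{Sums of scales and proof of Lemmas \ref{mann} and \ref{windows}}\label{secscales}

We quote two results. Mann's theorem \cite{Mann} says that if $B,B'$ are sets of nonnegative integers containing $0$, with $|B\cap[1,s]|\ge\beta s$ and $|B'\cap[1,s]|\ge\beta's$ for all $s$, then $|(B+B')\cap[1,s]|\ge\min\{1,\beta+\beta'\}s$ for all $s$. Green's removal lemma \cite[Theorem 1.5]{Gre} concerns four subsets of an abelian group of order $n$. If they contain $o(n^3)$ solutions of $x_1+\dots+x_4=0$, then all solutions can be destroyed by deleting $o(n)$ elements.

\begin{proof}[Proof of Lemma \ref{mann}]
Let $\epsilon=\alpha^2/1000$ and $\theta\le\epsilon$. If $\theta$ is small and the conclusion fails, the removal lemma in $\Z/10n\Z$ lets us delete at most $\epsilon n$ elements from each $A_i$ so that no quadruple has sum in $[n-3,n]$.

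For $i\ge2$, put $\sigma_i'=\sigma_i-\alpha/6$ and let the integer $t_i\in[0,n]$ minimize $|A_i\cap[0,t)|-\sigma_i't$. This function vanishes at $0$ and is at least $\alpha t/6-2\epsilon n$, so $t_i\le0.012\,\alpha n$. By minimality, $B_i=(A_i-t_i+1)\cap[1,\infty)$ satisfies $|B_i\cap[1,s]|\ge\sigma_i's$ for $s\le n-t_i$. In particular $1\in B_i$.

Put $t=t_2+t_3+t_4$. Apply Mann's theorem to the sets $B_i\cup\{0\}$, completed by all integers above $n-t_i$. Their sum has at least
$$(1-\sigma_1+\alpha/2)(n-t)>(1-\sigma_1+\epsilon)n$$
elements in $[1,n-t]$. One of them therefore equals $n-n_1-t$ with $n_1\in A_1$. The completion does not enter its representation. Replacing any zero summand by $1$, we obtain a quadruple with sum in $[n-3,n]$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{windows}]
We may assume $\sigma\le\frac12$. Put $\alpha=(\sigma-\frac14)/4$ and $p=\lceil10/\alpha\rceil$. Let $\epsilon\le\theta$ be small and $L_1$ large in terms of $\alpha$.

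Given an integer $L$, put $w=\lfloor N/L\rfloor$. Call $j\in[0,L)$ \emph{good} if $[(j-10)w,(j+10)w]\subset[0,N]$ and there are $s_i(j)\in[0,1]$ with
$$\Big|\sum_{t\le n<t'}f_i(n)-s_i(j)(t'-t)\Big|\le\epsilon w$$
for all $i$ and all $t\le t'$ in that interval. We take $s_1=s_2$ and $s_3=s_4$. There is $L_0=L_0(\epsilon,L_1)$ such that for some $L\in[L_1,L_0]$ all but $\epsilon L$ indices are good. Indeed, the rescaled partial sums of the $f_i$ are nondecreasing $1$-Lipschitz functions on $[0,1]$. For fixed functions of this kind, every large $L$ works with room to spare, by almost everywhere differentiability. The same $L$ then works for uniformly close functions, and the Arzel\`a--Ascoli theorem gives $L_0$.

Take $c\le\min\{\epsilon,1/(2L_0)\}$, put $n=pL-1$, and let
$$A_i=\{pj+r:\ j\text{ good},\ 0\le r<p(s_i(j)-\alpha)\}\subset[0,n).$$
The hypothesis gives $|A_i\cap[0,t)|\ge(\sigma-\alpha)t-p-4\epsilon pL$. So Lemma \ref{mann} applies with all four densities equal to $\sigma-2\alpha$. It gives at least $c(\alpha)n^3$ quadruples $pj_i+r_i$ with sum in $[pL-4,pL-1]$. At most $8pn^2$ of them have $j_1=j_2$ or $j_3=j_4$. By symmetry there is one with $j_1>j_2$ and $j_3>j_4$.

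Reducing modulo $p$, we see that $\sum r_i\ge p-4$. Hence the numbers $\sigma_i=s_i(j_i)>\alpha$ have sum at least $1+4\alpha-4/p\ge1+\alpha$. Also $L-4\le\sum j_i\le L-1$. Put $a_i=j_iw$ for $i\ge2$, and $a_1=N-w-a_2-a_3-a_4$. Then $0\le a_1-j_1w\le4w$ for large $N$, and \eqref{align} and \eqref{local} follow.
\end{proof}

\section{Convex hulls and proof of Lemma \ref{convex}}\label{secconvex}

Milman's theorem (\cite{Mil}, and \cite{MP} for nonsymmetric bodies) gives an absolute constant $C_1$ with the following property. For every compact convex $\mathcal C\subset\R^d$ there is an ellipsoid $\mathcal E$, possibly degenerate, such that each of $\mathcal C,\mathcal E$ is covered by $C_1^d$ translates of the other. Let $\B_n\subset\R^n$ be the ball of radius $\sqrt n$ about the origin. Its volume is at most $5^n$.

\begin{lemma}\label{volume}
For $j\le l$ and $r\le k$, let $Y_{j,r}\subset[0,1)^d$ be a finite set meeting at least $b^{\delta d}$ cubes of depth $1$. Put $\mathcal C_j=\frac1k\sum_r\operatorname{conv}Y_{j,r}$. Then $\sum_jS_j\mathcal C_j$ meets at least $C^{-d}b^{(m-5)dP}$ cubes of depth $P$ in $(\R^d)^m$. So does each of its translates.
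\end{lemma}

\begin{proof}
The set $Y_{j,r}+b^{-1}\B_d$ contains every cube of depth $1$ which meets $Y_{j,r}$. By the Brunn--Minkowski inequality,
$$\vol(\mathcal C_j+b^{-1}\B_d)\ge b^{\delta d-d}\ge(b^\delta/5)^d\vol(b^{-1}\B_d).$$
Let $\mathcal E_j$ be a Milman ellipsoid of $\mathcal C_j$, centered at the origin, with semiaxes $e_1\sqrt d,\dots,e_d\sqrt d$. Covering $\mathcal C_j$ by translates of $\mathcal E_j$, we get
$$\prod_i\max\{1,be_i\}\ge(b^\delta/10C_1)^d.$$
Covering $\mathcal E_j$ by translates of $\mathcal C_j\subset\B_d$, we get
$$\prod_i\max\{1,e_i\}\le\vol(\mathcal E_j+\B_d)/\vol\B_d\le(2C_1)^d.$$
As $b^{\delta/2}\ge20C_1^2$, at least $\delta d/2\ge d/m$ of the $e_i$ exceed $1/b$. So $\mathcal E_j\supset U_j\cap b^{-1}\B_d$ for a subspace $U_j$ of dimension at least $d/m$.

Let $\rho=b^{-P}$. The set $\sum S_j\mathcal E_j+\rho\B_{md}$ contains the ellipsoid
$$\Big(\frac1{mb^2}\sum_jS_jP_{U_j}S_j^*+\rho^2\Big)^{1/2}\B_{md}.$$
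By \eqref{span}, its volume is at least $C^{-d}\rho^{5d}\vol\B_{md}$. It is covered by $C_1^{ld}$ translates of $\sum S_j\mathcal C_j+\rho\B_{md}$, so the latter set obeys a bound of the same form. Dividing by $\vol(2\rho\B_{md})$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{convex}]
We choose each $\eta_{j,r}$ by descending through cubes which meet $Y_j$. The descent is arbitrary except from depth $n$ to depth $n+P$, for $n\in\cN$. Suppose we have reached cubes $Q_{j,r}$ of depth $n\in\cN$, and let $\mathcal F$ record the choices made so far. Since $n$ is rich, Lemma \ref{volume} and rescaling give $C^{-d}b^{(m-5)dP}$ points
$$z=\frac1k\sum_{j,r}S_jy_{j,r},\qquad y_{j,r}\in\operatorname{conv}(Y_j\cap Q_{j,r}),$$
in distinct cubes of depth $n+P$. Choose one uniformly at random.

Now we use Maurey's argument. Let $y_{j,r}'$ be independent random points of $Y_j\cap Q_{j,r}$ with means $y_{j,r}$. Then
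$$\E\Big|\frac1k\sum_{j,r}S_jy_{j,r}'-z\Big|^2\le\frac{lm^6d\,b^{-2n}}k=lm^6d\,b^{-2(n+P)}.$$
Fix an outcome which obeys this bound, and descend to the cubes of depth $n+P$ containing the $y_{j,r}'$.

Whatever the later choices, $|X-z|\le C\sqrt d\,b^{-n-P}$. Moreover, $X$ lies in a ball of radius $C\sqrt d\,b^{-n}$ determined by $\mathcal F$. By (E1) and (E3),
$$\Ent_{n,n+P}(X)\ge\Ent\big(\lfloor b^{n+P}X\rfloor\,\big|\,\mathcal F\big)-\Ent\big(\lfloor b^nX\rfloor\,\big|\,\mathcal F\big)\ge(m-5)dP-Cd.\qedhere$$
\end{proof}

\section{Application to Riemannian distance sets}\label{secdist}

To an algebraic curvature tensor $R$ we attach the form
$$K(\xi,h,\eta,\zeta)=R(\xi,\eta,\zeta,h)+R(\xi,\zeta,\eta,h).$$
Let $\mathcal R_{m,\kappa}$ be the set of $R$ for which $K$ is $(m,\kappa)$-nondegenerate. It is an open, $O(d)$-invariant cone. The following is proved in Section \ref{secrandom}.

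\begin{proposition}\label{random}
For every $m\ge16$ there is $\kappa>0$ such that for large $d$:
\begin{enumerate}
\item $\mathcal R_{m,\kappa}$ omits a proportion at most $e^{-d^2}$ of the unit sphere.
\item On every closed $d$-manifold, the smooth metrics with curvature everywhere in $\mathcal R_{m,\kappa}$ are $C^0$-dense. On the torus, the standard flat metric is a $C^\infty$ limit of real-analytic metrics of this kind.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorems \ref{main} and \ref{pointwise}]
Take $m$ from Theorem \ref{osc}, $\kappa$ from Proposition \ref{random}, $\gamma=2$ and $\mathcal R=\mathcal R_{m,\kappa}$. Let $\mathcal G$ be the set of metrics with curvature everywhere in $\mathcal R$. It is $C^2$-open. In view of Proposition \ref{random}, only the last assertion of Theorem \ref{pointwise} needs proof.

For each interval, the set of $x\in E$ such that $\Delta_{g,x}(E)$ contains it is closed. So the set $E'$ of exceptional $x$ is Borel. Suppose that $\dim_{\mathcal H}E'>\sigma d$. By Frostman's lemma, a compact subset of $E'$ supports a probability measure $\mu$ with $\mu(B(x,r))\lesssim r^{\sigma d}$. In normal coordinates at a point of its support, $\phi=d_g^2$ is smooth near the origin, and
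$$\phi(x,y)=|x-y|^2-\tfrac13R(x,y,y,x)+O\big((|x|+|y|)^5\big).$$
Thus $\partial_x^2\partial_y^2\phi(0,0)=-\frac23K$. By openness, $\partial_x^2\partial_y^2\phi$ is $(m,\kappa)$-nondegenerate near the origin. Restrict $\mu$ to a small cube centered there, normalize, and rescale to the unit cube.

Let $\nu_x$ be the image of $\mu$ under $\phi(x,\cdot)$. By Theorem \ref{osc},
$$\iint|\widehat{\nu_x}(\lambda)|\,d\lambda\,d\mu(x)<\infty.$$
So for $\mu$-almost every $x$, the probability measure $\nu_x$ has a continuous density, and its support contains an interval. Then so does $\Delta_{g,x}(E)$, contrary to $x\in E'$.
\end{proof}

\begin{remark}
The same threshold works for all configurations of $n$ points, once $d\ge d_0(\sigma,n)$. Consider the image of $\mu^n$ under $(\phi(x_i,x_j))_{i<j}$. To bound its Fourier transform at $(\lambda_{ij})$, freeze all points but the two with the largest $|\lambda_{ij}|$, and use \eqref{decay} with $\gamma>\binom n2$. It follows that if $g\in\mathcal G$ and $\dim_{\mathcal H}E>\sigma d$, then $\{(d_g(x_i,x_j))_{i<j}:x_i\in E\}$ has nonempty interior.
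\end{remark}

\section{Random curvature}\label{secrandom}

Let $\mathbf S$ be a $4$-tensor on $\R^n$, symmetric in its first two and in its last two arguments. We write its values as $[ab|ce]$ and think of it as the Hessian of a perturbation of the flat metric. The linearized curvature is
$$R[\mathbf S](a,b,c,e)=\tfrac12\big([ac|be]+[be|ac]-[ae|bc]-[bc|ae]\big),$$
and the associated form is
\begin{multline}\label{Klin}
K[\mathbf S](\xi,h,\eta,\zeta)=-[\xi h|\eta\zeta]-[\eta\zeta|\xi h]\\
+\tfrac12\big([\eta h|\xi\zeta]+[\xi\zeta|\eta h]+[\xi\eta|\zeta h]+[\zeta h|\xi\eta]\big).
\end{multline}
A \emph{configuration} consists of an $m$-independent sequence $h_1,\dots,h_m,\zeta_1,\dots,\zeta_l$ in $\R^n$, subspaces $U_j\subset\R^n$ of dimension $u=\lceil d/m\rceil$, and a subspace $W\subset(\R^n)^m$ of dimension $4d$. It is \emph{$(A,\rho)$-bad} for a form $K$ if $\|K\|\le Ad^2$ and, for all $j$,
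$$\|K_{\bh,\zeta_j}\|\le Ad,\qquad\|P_WK_{\bh,\zeta_j}P_{U_j}\|\le\rho d.$$
Suppose that a form $K$ on $\R^d$ with $\|K\|\le A_0d^2$ is zero or fails to be $(m,\kappa)$-nondegenerate. Taking for $W$ the span of the $4d$ lowest eigenvectors in Definition \ref{nondeg}, we see that
\begin{equation}\label{bad}
K\text{ has an $(mA_0,2A_0\sqrt\kappa)$-bad configuration.}
\end{equation}

\begin{lemma}\label{union}
Given $m\ge16$ and $A\ge1$, there is $\rho>0$ such that the following holds for large $d$ and $d\le n\le2d$. Let $\mathbf S$ be a standard Gaussian tensor with the above symmetries, and let $K'$ be independent of it. Then $K=\sqrt2K[\mathbf S]+K'$ has an $(A,\rho)$-bad configuration with probability at most $e^{-Ad^2}$.
\end{lemma}

\begin{proof}
In this proof $C$ depends only on $m$ and $A$. Take a $d^{-2}$-net of the $m$-independent sequences, and $\rho$-nets in operator norm of the projections $P_W$ and $P_{U_j}$. By the volume bound for nets, applied to isometric embeddings, this gives at most
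$$d^{Cd}(C/\rho)^{8md^2+2ldu}$$
configurations. If $K$ has a bad configuration, then one in the net satisfies
\begin{equation}\label{small}
\|P_WK_{\bh,\zeta_j}P_{U_j}\|\le C\rho d\qquad(j\le l).
\end{equation}

Fix a configuration. Let $e_1,\dots,e_m,f_1,\dots,f_l$ be the Gram--Schmidt orthonormalization of its vectors, and let $\xi,\eta$ run over an orthonormal basis of their orthogonal complement $Y$. The matrices $G^{ij}=([\xi e_i|\eta f_j])_{\xi,\eta}$ have independent Gaussian entries of variance $\frac14$. Condition on $K'$ and on all other coordinates of $\mathbf S$ in this basis of $\R^n$. By \eqref{Klin}, the compression of $K[\mathbf S]_{e_i,f_j}$ to $Y$ is $-G^{ij}+\frac12(G^{ij})^{t}$ plus a constant, and that of $K[\mathbf S]_{e_i,e_{i'}}$ is constant.

The map $G\mapsto-G+\frac12G^t$ has singular values at least $\frac12$. By $m$-independence, the Gram--Schmidt matrix has inverse of norm at most $C$. So, given also the $G^{ij'}$ with $j'<j$, the compression $Y\to Y^m$ of $K_{\bh,\zeta_j}$ is Gaussian with covariance at least $C^{-1}$. Compress it further to a map $U_j\cap Y\to W\cap Y^m$. This has at least $3du\ge3d^2/m$ entries. Hence \eqref{small} has probability at most $(C\rho)^{3ldu}$.

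Since $lu\ge m^2d$ and $m^2\ge16m$, the union bound proves the lemma when $\rho$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{random}]
(1) The map $\mathbf S\mapsto R[\mathbf S]$ and its adjoint commute with $GL(d)$, which acts absolutely irreducibly on curvature tensors. So if $\mathbf S$ is standard Gaussian, then $R[\mathbf S]/\|R[\mathbf S]\|$ is uniform on the unit sphere. For an absolute $A_0$ we have $\|\sqrt2K[\mathbf S]\|\le A_0d^2$, except with probability $e^{-2d^2}$. Now apply \eqref{bad} and Lemma \ref{union} with $n=d$.

(2) Let $n=2d$. Let $p$ be the product measure on $\Z^n$ whose factors give mass $\frac12$ to $0$, mass $\frac16$ to each of $\pm1$, and mass $\frac1{12}$ to each of $\pm2$. Its moments up to order four are those of a standard Gaussian. Consider the periodic field of symmetric forms
$$\mathsf g(x)=\sum_{\nu\in\Z^n}\sqrt{p(\nu)}\,\big(G_\nu\cos(\nu\cdot x)+G_\nu'\sin(\nu\cdot x)\big),$$
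where the $G_\nu,G_\nu'$ are independent standard Gaussian symmetric forms. Let $g_0$ be the Euclidean metric. Comparing covariances, we see that for each $x$ the Hessian $\partial^2\mathsf g(x)$ has the law of $\sqrt2\,\mathbf S+g_0\otimes G$, with $\mathbf S$ and $G$ independent and standard Gaussian. Put $K(x)=K[\partial^2\mathsf g(x)]$.

With probability at least $\frac12$, the Lipschitz constant of $K(\cdot)$ is at most $e^{A_1d}$, with $A_1$ absolute. Take an $e^{-2A_1d}$-net of the period cube. It has at most $e^{A_2d^2}$ points, with $A_2$ absolute. We claim that for an absolute $A_0$ the following holds at each net point, except with probability $e^{-2A_2d^2}$:
\begin{equation}\label{bounds}
\|K(x)\|\le A_0d^2,\qquad\min_{s\in\R}\|K(x)_{h,\zeta}-s\,\mathrm{Id}\|\le A_0d\quad(|h|,|\zeta|\le1).
\end{equation}
Indeed, Gaussian concentration bounds $\|\mathbf S\|$ by a multiple of $d^2$ and $\|G\|$ by a multiple of $d$. Together with a $\frac14$-net of pairs of unit vectors, it bounds all $\|K[\mathbf S]_{h,\zeta}\|$ by a multiple of $d$. By \eqref{Klin}, $K[g_0\otimes G]_{h,\zeta}$ is within $4\|G\|$ of $\frac12G(h,\zeta)\,\mathrm{Id}$. This proves the claim.

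Let $A$ be large in terms of $m,A_0,A_2$, and take $\rho$ from Lemma \ref{union}. Fix a field $\mathsf g$ which obeys the Lipschitz bound, and such that at every net point \eqref{bounds} holds and there is no $(A,\rho)$-bad configuration. Then \eqref{bounds} holds everywhere with $2A_0$ in place of $A_0$, and no $K(x)$ has an $(A/2,\rho/2)$-bad configuration.

If $\kappa$ is small, the restriction of $K(x)$ to any $d$-dimensional subspace $V$ is then $(m,\kappa)$-nondegenerate. Otherwise \eqref{bad} gives a $(2mA_0,4A_0\sqrt\kappa)$-bad configuration for the restriction. By the second bound in \eqref{bounds},
$$\|K(x)_{h,\zeta}\|\le\sqrt2\,\|P_VK(x)_{h,\zeta}P_V\|+5A_0d,$$
so this configuration is $(A/2,\rho/2)$-bad for $K(x)$, which is impossible.

By the theorems of Whitney and Nash--Kuiper \cite{Nash, Kui}, every metric on $M$ is induced by a $C^1$ immersion into $\R^{2d}$. It is therefore a $C^0$ limit of metrics $\iota^*g_0$ with $\iota$ a smooth immersion. Fix $\iota$ and put
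$$g_t=\iota^*\big(g_0+t^3\mathsf g(\cdot/t^2)\big).$$
As $t\to0$, the ambient metric tends to $g_0$ in $C^1$, so the second fundamental form of $\iota$ stays bounded. By the Gauss equation, $t$ times the curvature of $g_t$ at $x$ differs by $o(1)$, uniformly in $x$, from the restriction of $R[\partial^2\mathsf g(\iota(x)/t^2)]$ to the tangent space. Up to $O(d)$, these restrictions lie in a compact subset of the open set $\mathcal R_{m,\kappa}$. Hence the curvature of $g_t$ lies in $\mathcal R_{m,\kappa}$ for small $t$.

On the torus $(\R/2\pi\Z)^d$, the same reasoning applies to the restriction of $g_0+t\,\mathsf g$ to $\R^d\times\{0\}$. These metrics are real-analytic and tend to the flat metric in $C^\infty$.
\end{proof}

\end{document}
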